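\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathcal C}
\def\A{\mathcal A}
\def\N{\mathcal N}
\def\Lie{\mathcal L}
\def\a{\alpha}
\def\l{\lambda}
\def\e{\varepsilon}
\def\z{\zeta}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Flows on surfaces with conjugate points]{The inverse problem for flows on surfaces\\ with conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask which flows on the unit circle bundle of a closed surface are geodesic flows. We show that, on any compact set of vectors whose geodesics have conjugate points, every reversible Reeb flow close to the geodesic flow is smoothly conjugate to the geodesic flow of a conformal metric. Without reversibility, a magnetic field has to be added. The proof rests on a tame right inverse for the transport equation of the ray transform. It follows that there are metrics arbitrarily $C^\infty$-close to the round metric of $S^2$ whose geodesic flow has positive metric entropy, that the $C^\infty$ closing lemma holds for positively curved spheres, and that no positively curved sphere is determined by its geodesic flow.
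\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed oriented Riemannian surface with unit circle bundle $\pi:SM\to M$. Write $X$ for the geodesic vector field, $V$ for the generator of the rotations of the fibres, and $\iota(x,v)=(x,-v)$. A \emph{general flow} in the sense of Zhou \cite{Z} is the flow on $SM$ of an equation $\nabla_{\gamma'}\gamma'=E(\gamma,\gamma')$ for unit speed curves. On a surface its generator is $X+\l V$ with $\l\in C^\infty(SM)$. The flow is \emph{magnetic} if $\l$ is a function on $M$.

Conservative flows are conveniently described by contact forms. The field $X$ is the Reeb field of the form $\a_{(x,v)}=g(v,d\pi\,\cdot)$. More generally, the geodesic flow of a Finsler metric $F$, carried to $SM$ by radial projection, is the Reeb flow of the Hilbert form $d_vF$. Up to a time change it is a general flow. For the Randers metric $F=(1+h)|v|_g+\beta(v)$, where $h$ is a function and $\beta$ a $1$-form on $M$, the Hilbert form is
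\begin{equation}\label{randers}
(1+h)\a+\pi^*\beta .
\end{equation}
Its orbits are the magnetic geodesics of the metric $(1+h)^2g$ with field $d\beta$. For $\beta=0$ its Reeb flow is the geodesic flow of $(1+h)^2g$. We call a $1$-form $\a'$ on $SM$ \emph{reversible} if $\iota^*\a'=-\a'$. Reversible Finsler metrics have reversible Hilbert forms. Our question is the following.

\emph{Given a reversible Reeb flow close to the geodesic flow of $g$, is it the geodesic flow of some Riemannian metric, up to a change of coordinates in $SM$?}

The data depend on three variables and the unknown on two, so one expects a negative answer. We show that the answer is positive wherever there are conjugate points. Let $\C\subset SM$ be the set of vectors whose complete geodesic contains a pair of conjugate points. This set is open and invariant under the flow and under $\iota$. If $g$ has positive curvature, then $\C=SM$. We write $|\cdot|_r$ for $C^r$ norms. Functions, forms and maps are smooth unless we say otherwise.

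\begin{Theorem}\label{main}
Let $K\subset\C$ be compact, and let $l\in\mathbb N$ and $\e>0$. For every $1$-form $\a'$ on $SM$ sufficiently $C^\infty$-close to $\a$ there are a function $h$ and a $1$-form $\beta$ on $M$, and a diffeomorphism $\Psi$ of $SM$, such that
$$\Psi^*\a'=(1+h)\a+\pi^*\beta\quad\text{on }K .$$
Here $|h|_l+|\beta|_l<\e$, and $\Psi$ is $\e$-close to the identity in $C^l$. If $\a'$ is reversible, one can take $\beta=0$.
\end{Theorem}

Thus, on a positively curved sphere, every reversible Finsler metric close to $g$ has the same geodesic flow as a Riemannian metric, up to a smooth conjugacy that preserves time. Also, every general flow close to $X$ that preserves a volume form close to the Liouville form is orbit equivalent to a magnetic flow. Indeed $H^2(SS^2;\R)=0$, so its generator spans the kernel of $d\a'$ for some $\a'$ close to $\a$.

Some hypothesis on $K$ is necessary. Take a flat torus and a translation invariant non-Euclidean norm. A Riemannian metric realizing this norm as in the theorem, with $K=SM$, would have a unit circle bundle foliated by invariant graphs. It would be flat by Hopf's theorem, and the lengths of closed geodesics would force the norm to be Euclidean.

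The linear statement behind Theorem \ref{main} is the surjectivity of the ray transform in its transport form. A real function on $SM$ has \emph{degree at most one} if it is of the form $h(x)+\beta_x(v)$.

\begin{Theorem}\label{linear}
Let $K\subset\C$ be compact. There are $d\in\mathbb N$ and $\delta>0$ with the following property. For each $\l$ of degree at most one with $|\l|_d\le\delta$ there is a linear map $k\mapsto(f,u)$ on real functions on $SM$ such that $f$ has degree at most one,
$$(X+\l V)u+f=k\quad\text{on }K,$$
and
\begin{equation}\label{tame}
|f|_r+|u|_r\le C_r\big(|k|_{r+d}+|\l|_{r+d}|k|_d\big),\qquad r\ge0 .
\end{equation}
\end{Theorem}

In particular $f$ and $k$ have the same integral over every closed orbit in $K$.

A change of metric affects all directions over a point at once. For this reason many perturbation theorems known for Reeb flows have not been available for geodesic flows. Theorem \ref{main} transfers them. We call a closed geodesic \emph{elliptic} if its linearized return map is conjugate to a rotation, the identity included. Metric entropy refers to the Liouville measure.

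\begin{Corollary}\label{entropy}
If $g$ has an elliptic closed geodesic, then $g$ is a $C^\infty$ limit of conformal metrics whose geodesic flows have positive metric entropy. In particular there are such metrics of positive curvature on $S^2$, arbitrarily $C^\infty$-close to the round metric.
\end{Corollary}

By the solution of Weyl's embedding problem, the last metrics are those of smooth strictly convex surfaces in $\R^3$. Contreras and Mazzucchelli \cite{CM} proved that a $C^2$-generic metric on a closed surface is Anosov or has an elliptic closed geodesic. Hence metrics of positive metric entropy are $C^2$-dense on every closed oriented surface.

\begin{Corollary}\label{closing}
Let $U\subset SM$ be open and nonempty, and suppose that the closure of the union of the orbits through $U$ lies in $\C$. Then $g$ is a $C^\infty$ limit of conformal metrics that have a closed geodesic with a tangent direction in $U$. If $g$ has positive curvature, this holds for every nonempty open $U$.
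\end{Corollary}

We also determine that the solution of the inverse problem is far from unique.

\begin{Corollary}\label{flexible}
Suppose $\C=SM$. There is an infinite dimensional space $\N\subset C^\infty(M)$ with the following property. For $h_0\in\N$, $l\in\mathbb N$ and small $s$, there is $h_s\in C^\infty(M)$ with $|h_s-sh_0|_l=O(|s|^{3/2})$ such that the geodesic flows of $(1+h_s)^2g$ and $g$ are smoothly conjugate, with time preserved. If $h_0$ lies outside a subspace of dimension at most $6$, these metrics are not isometric to $g$ for small $s\ne0$.
\end{Corollary}

So no positively curved sphere is determined by its geodesic flow or its length spectrum, even among nearby conformal metrics.

Conjugate points play different roles in dimension two and in higher dimensions. In dimension at least three, Uhlmann and Vasy \cite{UV} inverted the geodesic ray transform under a convex foliation condition that allows conjugate points, and Zhou \cite{Z} did the same for general flows. On surfaces, singularities at conjugate points can cancel in the data, and stability is lost \cite{SU,MSU}. The classical rigidity theorems for surfaces \cite{Cr,Ot,PU,GLP} assume that there are no conjugate points. Our point is that the loss of stability comes with a gain of surjectivity.

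The closest earlier result is Guillemin's construction of Zoll metrics \cite{Gu} by a Nash--Moser argument based on the Funk transform. For the round metric, Corollary \ref{flexible} is essentially his theorem. Related constructions of Zoll objects are in \cite{AMN,ABB}. These works use that all the curves or hypersurfaces involved close up, whereas we assume nothing about the dynamics. Further examples of distinct metrics with conjugate flows are in \cite{CK}. For general metrics it was known how to perturb finite jets of a return map \cite{KT,CP}, but not the map itself.

Metrics on $S^2$ with positive metric entropy were built by Donnay \cite{Do} and by Burns and Gerber \cite{BG}. Their examples have regions of negative curvature. Knieper and Weiss \cite{KW} obtained positive \emph{topological} entropy in positive curvature. Burago and Ivanov \cite{BI} obtained positive metric entropy for \emph{Finsler} perturbations of the round $S^4$. To our knowledge the existence of a positively curved Riemannian metric with positive metric entropy was open; see the problem list \cite{BM}. The chaotic maps that we realize are those of Berger and Turaev \cite{BT}. As for closing lemmas, Rifford \cite{Ri} closed geodesics by $C^1$-small changes of the metric. Irie \cite{Ir} proved the $C^\infty$ closing lemma for Reeb flows in dimension three, and for generic metrics he obtained density of closed geodesics in $M$, rather than in $SM$. Their equidistribution in $M$ \cite{LS}, together with the study of invariant measures with uniform projection \cite{Han}, suggests another route to Corollary \ref{closing} on the sphere.

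The proof uses the fibrewise Fourier decomposition of Guillemin and Kazhdan \cite{GK}, and the observation of Pestov and Uhlmann \cite{PU} that projection onto the positive modes commutes with $X$ up to terms of low degree. The vertical frequency of a singularity evolves along the flow as a Jacobi field. When there are conjugate points it changes sign, so every singularity can be moved to a place where the projection removes it. This solves the linear problem up to a finite dimensional obstruction. Fibrewise holomorphic first integrals form an algebra (compare \cite{BLP}), and we use this to show that the obstruction vanishes. Moser's iteration \cite{Mo} completes the proof. The method is two-dimensional, because in higher dimensions most Jacobi fields never vanish. It also gives no estimate for the size of the neighborhood of $\a$.

\section{Proof of the main theorem}

Put $X^\perp=[V,X]$, so that $[X,X^\perp]=\kappa V$, where $\kappa$ is the curvature. A function on $SM$ has Fourier modes $u_m$ with $Vu_m=imu_m$. The operator $X$ sends mode $m$ to modes $m\pm1$; see \cite{PSU} for these facts. Throughout, $\l$ has degree at most one,
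$$W=X+\l V,\qquad L_\l(f,u)=Wu+f,$$
and $\phi_t$ is the flow of $W$. Thus $W$ sends mode $m$ to modes $m-1,m,m+1$. Let $\Pi_j$ be the projection onto the modes $m\ge j$. In a local trivialization $(x,\theta)$ of $SM$ it commutes with all derivatives, and $|\Pi_ju|_r\le C_r|u|_{r+1}$. We have
\begin{equation}\label{modes}
\Pi_1u=\Pi_1w\quad\Longrightarrow\quad\Pi_2Wu=\Pi_2Ww .
\end{equation}

We use the standard interpolation inequalities and the resulting tame estimates for products, compositions and flows \cite{Ha}. In particular, if $|\l|_1\le1$ and $t$ is bounded, then $|\phi_t|_r\le C_r(1+|\l|_r)$, also for derivatives in $t$, and
$$|u\circ\phi_t|_r\le C_r(|u|_r+|\l|_r|u|_1).$$
The integer $d$ may increase, and $\delta$ may decrease, finitely many times below. They never depend on $r$.

We first solve the linear problem up to a smoothing operator.

\begin{Lemma}\label{parametrix}
Let $K_1\subset\C$ be compact. For $|\l|_d\le\delta$ there are linear maps $S_\l:k\mapsto(f,u)$, with $f$ of degree at most one, and $R_\l$, such that
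$$k=L_\l S_\l k+R_\l k\quad\text{in a neighborhood of }K_1 .$$
The map $S_\l$ satisfies \eqref{tame}. The operator $R_\l$ has a smooth kernel and satisfies
\begin{equation}\label{Rest}
|R_\l k|_r\le C_r(1+|\l|_{r+d})|k|_0 .
\end{equation}
Moreover $R_\l\to R_0$ in the operator norm on $C^0$ as $|\l|_d\to0$.
\end{Lemma}

\begin{proof}
Let $y\in\C$ and $0\ne\z\in T_y^*SM$, and take $\l=0$ for the moment. The function $J(t)=\<\z,(\phi_t)_*V\>$ satisfies
$$J(0)=\<\z,V\>,\qquad J'(0)=\<\z,X^\perp\>,\qquad J''(t)+\kappa(\pi\phi_{-t}y)J(t)=0 .$$
If $\<\z,X\>=0$, then $J$ is a nontrivial Jacobi field along the geodesic of $y$. This geodesic has conjugate points, so by Sturm's theorem $J$ has a zero, and it changes sign there. Hence either $\<\z,X\>\ne0$, or $J(t_0)<0$ for some $t_0$. Both conditions are open in $(y,\z)$ and persist for $C^1$-small $\l$.

By compactness we can therefore make the following choices, independently of $\l$. There are finitely many coordinate patches, with coordinates $z\in\R^3$, carrying cutoffs $\rho$ whose sum $\chi_1$ equals $1$ near $K_1$. Each patch carries a second cutoff $\tilde\rho$, equal to $1$ on $\supp\rho$, and a finite partition of unity of $\R^3_\z$ by symbols $q$ of order zero. Each $q$ either has compact support, or vanishes for $|\z|<1$ and satisfies one of
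$$\text{(i)}\quad|\<\z,W\>|\ge c|\z|,\qquad\qquad\text{(ii)}\quad\<\z,(\phi_{t_0})_*V\>\le-c|\z|$$
on $\supp\tilde\rho\times\supp q$. Here $c>0$, and $t_0$ depends only on the patch and on $q$. Enumerate the operators $\tilde\rho\,q(D)\rho$ as $Q_j$. Then $\sum Q_jk=\chi_1k$, and
\begin{equation}\label{Q}
Q_jk=(2\pi)^{-3}\int q(\z)\,\widehat{\rho k}(\z)\,E_\z\,d\z,\qquad E_\z=\tilde\rho\,e^{iz\cdot\z}.
\end{equation}

To $Q_j$ we attach a compactly supported probability measure $\sigma_j$ on $\R$. It has a smooth density in case (i), it is the point mass at $t_0$ in case (ii), and it is the point mass at $0$ if $q$ has compact support. Put
$$P_jv=\int v\circ\phi_t\,d\sigma_j(t),\qquad w=-\sum_j\int\!\!\int_0^t(Q_jk)\circ\phi_s\,ds\,d\sigma_j(t).$$
Then $\chi_1k=Ww+\sum P_jQ_jk$. Let $u=2\re\Pi_1w$, and let $f$ be the sum of the modes $|m|\le1$ of the real function $\chi_1k-Wu$. Since $\Pi_1u=\Pi_1w$, \eqref{modes} gives
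$$\chi_1k=Wu+f+R_\l k,\qquad R_\l k=2\re\sum_j\Pi_2P_jQ_jk .$$
By Sobolev embedding, $|Q_jk|_r\le C_r|k|_{r+2}$. So $S_\l k=(f,u)$ satisfies \eqref{tame}.

It remains to estimate $R_\l$. We claim that for all $r$ and $N$, and $\z\in\supp q$,
\begin{equation}\label{osc}
|\Pi_2P_jE_\z|_r\le C_{r,N}(1+|\l|_{r+N+3})\,(1+|\z|)^{-N}.
\end{equation}
This is clear if $q$ has compact support.

In case (ii), put $\Phi=z\circ\phi_{t_0}$, so that $P_jE_\z=\tilde\rho(\Phi)e^{i\z\cdot\Phi}$. We work in a trivialization $(x,\theta)$. Say that a function has \emph{weight $p$} if it is a finite sum of terms
$$b(\Phi,D\Phi)\prod_\nu\partial^{\gamma_\nu}\Phi,\qquad|\gamma_\nu|\ge2,\qquad\sum_\nu(|\gamma_\nu|-1)\le p,$$
where $b$ is smooth with uniformly bounded derivatives. Differentiation raises the weight by at most one. Since $|\Phi|_1$ is bounded, interpolation bounds a function of weight $p$ by $C(1+|\l|_{p+1})$.

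A derivative of $P_jE_\z$ of order at most $r$ is a sum of terms $|\z|^na_ne^{i\z\cdot\Phi}$, where $0\le n\le r$ and $a_n$ has weight $r-n$. The $m$-th Fourier coefficient of such a term is an integral in $\theta$ with phase $\z\cdot\Phi-m\theta$. For $m\ge2$, condition (ii) gives
$$\partial_\theta(\z\cdot\Phi-m\theta)\le-c|\z|-m$$
on the support of $a_n$. Each integration by parts in $\theta$ therefore gains a factor $(|\z|+m)^{-1}$ and raises the weight by one. After $n+N+1$ of them the coefficient is bounded by
$$C(1+|\l|_{r+N+2})(|\z|+m)^{-N-1}.$$
Summing over $m\ge2$ gives \eqref{osc}.

In case (i), put $\Phi(t,y)=z(\phi_ty)$. Now $|\partial_t(\z\cdot\Phi)|\ge c|\z|$ on the support of $\tilde\rho(\Phi)$. The same argument, with integration by parts in $t$, bounds $|P_jE_\z|_{r+1}$ by the right side of \eqref{osc}. This proves the claim.

By \eqref{Q} and \eqref{osc}, the kernel of $R_\l$ is smooth. Since $|\widehat{\rho k}|\le C|k|_0$, the choice $N=4$ gives \eqref{Rest}. For fixed $\z$, the function $\Pi_2P_jE_\z$ converges uniformly to its value at $\l=0$ as $|\l|_d\to0$. The last assertion follows by dominated convergence.
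\end{proof}

Next we show that there is no obstruction. We identify functions with distributions by the Liouville measure, for which $X$ is antisymmetric.

\begin{Lemma}\label{cokernel}
Let $K_1\subset\C$ be compact. A real distribution $F$ on $SM$ that is supported in $K_1$ and annihilates the range of $L_0$ is zero.
\end{Lemma}

\begin{proof}
Let $\mathcal Z$ be the space of such distributions. It consists of the real $F$ with
\begin{equation}\label{Z}
\supp F\subset K_1,\qquad XF=0,\qquad F_m=0\ \text{ for }|m|\le1 .
\end{equation}
By Lemma \ref{parametrix}, $\<F,k\>=\<F,R_0k\>$ for all $k$. So $F$ is a fixed point of the transpose of $R_0$, which has a smooth kernel. Hence $\mathcal Z$ consists of smooth functions and is finite dimensional.

Suppose that $0\ne F\in\mathcal Z$, and let $G=\Pi_2F$. Then $F=G+\overline G$. The function $XG$ has only modes $m\ge1$, and $X\overline G$ has only modes $m\le-1$. Their sum vanishes, so $XG=0$. Outside $K_1$ the function $G$ is purely imaginary. Consequently, for each odd $p\ge1$, the function $G^p$ is a first integral, has only modes $m\ge2$, and is purely imaginary outside $K_1$. Thus $\re G^p$ satisfies \eqref{Z}.

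If $G_{m_0}$ is the lowest nonzero mode of $G$, then the lowest nonzero positive mode of $\re G^p$ is $\frac12(G_{m_0})^p$, of order $pm_0$. These functions are therefore linearly independent. This contradicts $\dim\mathcal Z<\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
Choose $0\le\chi\le1$, equal to $1$ on $K$, with support $K_1\subset\C$. By Lemma \ref{cokernel} and the Hahn--Banach theorem, the restrictions to $K_1$ of the functions $L_0(f,u)$ are dense in $C^0(K_1)$. The kernel of $R_0$ is a uniform limit of finite sums of products. Hence there is an operator of finite rank
$$S'k=\sum_i\Big(\int_{SM}k\,\omega_i\Big)(f^i,u^i),$$
with smooth $\omega_i,f^i,u^i$ and $f^i$ of degree at most one, such that $\chi(R_0-L_0S')$ has norm at most $1/4$ on $C^0$. Put
$$T_\l=\chi\,(R_\l-L_\l S').$$
For small $\delta$ this operator has norm at most $1/2$ on $C^0$, and it satisfies \eqref{Rest}. So $k'=(1-T_\l)^{-1}k=k+T_\l k'$ is smooth, and
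$$|k'|_r\le|k|_r+C_r(1+|\l|_{r+d})|k|_0 .$$
On $K$, Lemma \ref{parametrix} gives
$$L_\l(S_\l+S')k'=k'-T_\l k'=k .$$
We take $(f,u)=(S_\l+S')k'$. After increasing $d$, it satisfies \eqref{tame}.
\end{proof}

We turn to the nonlinear problem. Let $\A$ be the linear space of the forms $A=h\a+\pi^*\beta$. Such a form is reversible exactly when $\beta=0$. We may enlarge the compact sets below so that they are invariant under $\iota$.

\begin{Lemma}\label{forms}
Let $K'\subset\C$ be compact and $\iota$-invariant. For $A\in\A$ with $|A|_d\le\delta$, there is a linear map $G_A$ that sends a $1$-form $e$ on $SM$ to a pair $(B,Z)$, where $B\in\A$ and $Z$ is a vector field on $SM$, such that
$$B+\Lie_Z(\a+A)=e\quad\text{on }K',\qquad|G_Ae|_r\le C_r\big(|e|_{r+d}+|A|_{r+d}|e|_d\big).$$
If $A$ and $e$ are reversible, we can arrange that $B$ is reversible and $Z$ is $\iota$-invariant.
\end{Lemma}

\begin{proof}
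The form $a=\a+A$ is a contact form. Let $(\a,\a^\perp,\omega)$ be the coframe dual to $(X,X^\perp,V)$. Then $d\a=\omega\wedge\a^\perp$, and $\pi^*d\beta=b\,\a\wedge\a^\perp$ for a function $b$ on $M$. So
$$da=\big((b-X^\perp h)\a+(1+h)\omega\big)\wedge\a^\perp .$$
The kernel of $da$ is therefore spanned by
$$W=X+\l V,\qquad\l=\frac{X^\perp h-b}{1+h}.$$
This $\l$ has degree at most one, and $|\l|_r\le C_r|A|_{r+1}$.

Apply Theorem \ref{linear} to $k=e(W)$. Since $\a(W)=1$ and $d\pi(W)=v$, there is a unique $B\in\A$ with $B(W)=f$. Define $Z$ by
$$a(Z)=u,\qquad i_Zda=e-B-du\quad\text{on }\ker a .$$
The form $B+\Lie_Za-e=B+du+i_Zda-e$ vanishes on $\ker a$. Its value on $W$ is $f+Wu-k$, which vanishes on $K'$. The estimate follows from \eqref{tame}. In the reversible case, $(-\iota^*B,\iota_*Z)$ solves the same equation, and we take the average of the two solutions.
\end{proof}

Theorem \ref{main} is the case $A=0$, $e=\a'-\a$ of the next proposition.

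\begin{Proposition}\label{NM}
Let $K\subset\C$ be compact and $l\in\mathbb N$. There are $l'\in\mathbb N$ and $\eta_0>0$ with the following property. If $A\in\A$ and the $1$-form $e$ satisfy $|A|_{l'}\le\eta_0$ and $\eta=|e|_{l'}\le\eta_0$, then there are $A'\in\A$ and a diffeomorphism $\Psi$ such that
$$\Psi^*(\a+A+e)=\a+A'\quad\text{on }K,\qquad|A'-A|_l+\operatorname{dist}_{C^l}(\Psi,\mathrm{id})\le\eta^{3/4}.$$
If $A$ and $e$ are reversible, so is $A'$.
\end{Proposition}

\begin{proof}
Choose an $\iota$-invariant cutoff $\chi$, equal to $1$ near $K$, with support $K'\subset\C$. Let $G_A$ be given by Lemma \ref{forms}. We may assume $l\ge d+2$ and $\eta>0$. For $\Lambda\ge1$, let $\mathcal S_\Lambda$ be smoothing operators with
$$|\mathcal S_\Lambda v|_{r'}\le C\Lambda^{r'-r}|v|_r,\qquad|v-\mathcal S_\Lambda v|_r\le C\Lambda^{r-r'}|v|_{r'}\qquad(r\le r').$$
On $\A$ we smooth $h$ and $\beta$ on $M$. On vector fields we choose $\mathcal S_\Lambda$ to commute with $\iota_*$.

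Put $A_0=A$, $e_0=\chi e$ and $\Lambda_{j+1}=\Lambda_j^{3/2}$, with $\Lambda_0$ chosen below. Given $A_j$ and $e_j$, write $a_j=\a+A_j$ and set
$$(B_j,Z_j)=\mathcal S_{\Lambda_j}G_{A_j}e_j,\qquad A_{j+1}=A_j+B_j,\qquad e_{j+1}=\chi\big(\psi_j^*(a_j+e_j)-a_{j+1}\big).$$
Here $\psi_{j,t}$ is the flow of $-Z_j$ and $\psi_j=\psi_{j,1}$. These formulas preserve reversibility. We have
\begin{equation}\label{error}
\begin{split}
\psi_j^*(a_j+e_j)-a_{j+1}={}&\big(e_j-B_j-\Lie_{Z_j}a_j\big)+\big(\psi_j^*e_j-e_j\big)\\
&-\int_0^1\big(\psi_{j,t}^*\Lie_{Z_j}a_j-\Lie_{Z_j}a_j\big)\,dt .
\end{split}
\end{equation}

For $r\ge d+1$, let
$$\e_j=|e_j|_d,\qquad N_j(r)=1+|A_j|_{r+d+1}+|e_j|_{r+d}.$$
Suppose that
\begin{equation}\label{hyp}
|A_j|_{d+2}\le\delta,\qquad\Lambda_j^{d+2}\e_j\le1 .
\end{equation}
Then $|G_{A_j}e_j|_0\le C\e_j$ and $|G_{A_j}e_j|_r\le C_rN_j(r)$. Hence, for all $i\ge0$,
\begin{equation}\label{BZ}
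|B_j|_i+|Z_j|_i\le C_i\Lambda_j^i\e_j,\qquad|B_j|_{r+d+1}+|Z_j|_{r+d+1}\le C_r\Lambda_j^{d+1}N_j(r).
\end{equation}

We estimate the three terms of \eqref{error} in $C^d$, after multiplication by $\chi$. On $K'$ the first term is the image of $(1-\mathcal S_{\Lambda_j})G_{A_j}e_j$ under the first order operator $(B,Z)\mapsto B+\Lie_Za_j$. It contributes at most $C_r\Lambda_j^{d+1-r}N_j(r)$. The second contributes at most $C|Z_j|_{d+1}|e_j|_{d+1}$, and by interpolation
$$|e_j|_{d+1}\le C_r\big(\Lambda_j\e_j+\Lambda_j^{1-r}N_j(r)\big).$$
The third contributes at most $C|Z_j|_{d+2}^2$. In $C^{r+d}$, all three are bounded by $C_r\Lambda_j^{d+1}N_j(r)$, by \eqref{BZ} and the tame estimates. With $\nu=2d+4$ we obtain
\begin{equation}\label{rec}
\e_{j+1}\le C_r\big(\Lambda_j^\nu\e_j^2+\Lambda_j^{\nu-r}N_j(r)\big),\qquad N_{j+1}(r)\le C_r\Lambda_j^{\nu-1}N_j(r).
\end{equation}

Fix integers $\mu>\max(2\nu,4l)$ and $r_0>3\nu+3\mu/2$, and let $l'=r_0+d+1$. Take $\Lambda_0=(C\eta)^{-1/\mu}$, where $C$ is a fixed constant such that $\e_0\le C\eta$. If $\eta_0$ is small, then $\Lambda_0$ is large, and \eqref{rec} gives by induction
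$$\e_j\le\Lambda_j^{-\mu},\qquad N_j(r_0)\le\Lambda_j^{2\nu}.$$
The hypothesis \eqref{hyp} is maintained during the induction, because \eqref{BZ} gives
\begin{equation}\label{sum}
\sum_j\big(|B_j|_l+|Z_j|_l\big)\le C\Lambda_0^{l-\mu}\le C'\eta^{1-l/\mu}=o(\eta^{3/4}).
\end{equation}

To prove smoothness, let $r\ge d+1$ be arbitrary. The second inequality in \eqref{rec} shows that $N_j(r)=O(\Lambda_j^{2\nu})$ as $j\to\infty$. Write $\e_j=\Lambda_j^{-\mu_j}$. The first inequality gives
$$\mu_{j+1}\ge\tfrac23\min(2\mu_j-\nu,\ r-3\nu)-o(1).$$
Since $\mu_j\ge\mu>2\nu$ and $r$ is arbitrary, $\mu_j\to\infty$. By \eqref{BZ}, the series $\sum(|B_j|_i+|Z_j|_i)$ converges for every $i$. Therefore $A_j\to A'$ and $\Psi_j=\psi_0\circ\dots\circ\psi_j\to\Psi$ in $C^\infty$, and $\Psi$ is a diffeomorphism. The required bounds follow from \eqref{sum}.

Finally, $\psi_j^*(a_j+e_j)=a_{j+1}+e_{j+1}$ wherever $\chi=1$. By \eqref{sum}, every composition $\psi_i\circ\dots\circ\psi_j$ maps $K$ into $\{\chi=1\}$ if $\eta_0$ is small. So $\Psi_j^*(\a+A+e)=a_{j+1}+e_{j+1}$ on $K$. Letting $j\to\infty$ completes the proof.
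\end{proof}

\section{Proofs of the corollaries}

If Theorem \ref{main} is applied to a compact neighborhood of $K$ in $\C$, with $\e$ small, then $\Psi^{-1}$ carries every orbit of $\a'$ contained in $K$ to an orbit of \eqref{randers}. We use the theorem in this form. It first gives complete freedom to perturb a return map.

\begin{Lemma}\label{return}
Let $\gamma\subset\C$ be a closed orbit and $\Sigma$ a small transversal disc, with area form $d\a$. Let $D\subset\Sigma$ be a sufficiently small closed disc around $\gamma\cap\Sigma$, and $\mathcal P:D\to\Sigma$ the return map. Let $\Theta$ be an area preserving diffeomorphism of $D$ with compact support in the interior. If $\Theta$ is sufficiently $C^\infty$-close to the identity, then $\mathcal P\circ\Theta$ is conjugate, by an area preserving map, to a return map of the geodesic flow of a conformal metric. This metric can be taken to tend to $g$ in $C^\infty$ as $\Theta$ tends to the identity.
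\end{Lemma}

\begin{proof}
The orbits $\gamma$ and $\iota\gamma$ are disjoint: if $\phi_t(y)=\iota y$, then $\phi_{t/2}(y)$ would be a fixed point of $\iota$. For small $D$, the tube formed by the orbit segments from $D$ to $\Sigma$ therefore lies in $\C$ and is disjoint from its image under $\iota$. Let $K$ be the union of the two tubes.

In a short flow box $[0,t_0]\times D$ we have $\a=dt+\a|_D$. Scaling the generating function of $\Theta$ joins $\Theta$ to the identity. So $\Theta$ is the time $t_0$ map of a field $Y_t$ with $i_{Y_t}d\a|_D=d_Dk$, where $k$ is small and compactly supported in the interior of the box. The kernel of $d(\a+k\,dt)$ is spanned by $\partial_t+Y_t$. Hence the reversible form
$$\a'=\a+k\,dt-\iota^*(k\,dt)$$
has return map $\mathcal P\circ\Theta$ on $D$, and the corresponding orbit segments lie in $K$. Apply Theorem \ref{main}.
\end{proof}

We use the following theorem of Berger and Turaev \cite[Theorem A]{BT}, for the closed disc. \emph{An area preserving diffeomorphism with a non-hyperbolic periodic point is a $C^\infty$ limit of area preserving diffeomorphisms with positive metric entropy.}

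\begin{proof}[Proof of Corollary \ref{entropy}]
Let $\gamma$ be elliptic, with period $T$ and rotation angle $\vartheta$. A nontrivial Jacobi field with $J(0)=0$ satisfies $J(jT)=c\sin j\vartheta$ for $j\in\mathbb Z$ if $\sin\vartheta\ne0$, with $c\neq0$, and $J(jT)=0$ otherwise. In both cases it has further zeros. So $\gamma\subset\C$, and Lemma \ref{return} applies.

Fix $N$. We make three area preserving perturbations of $\mathcal P$, each supported in the interior of $D$ and arbitrarily $C^N$-small. First, compose with a map that is a small rotation near the fixed point, so that $\vartheta/2\pi$ becomes irrational. Second, use the Birkhoff normal form. In suitable area preserving coordinates the map agrees at the fixed point, to order $N+2$, with a map preserving all circles centered there. Cutting off the generating function of the remainder at a small radius makes the two maps equal near the fixed point. The map now has an invariant closed disc $D_0$ containing an elliptic fixed point. Third, apply the theorem of Berger and Turaev on $D_0$, and extend the perturbation to $D$ by extending its generating function.

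We obtain $\Theta$, arbitrarily $C^N$-close to the identity, such that $\mathcal P\circ\Theta$ preserves $D_0$ and has positive metric entropy there. Lemma \ref{return} realizes this map by a conformal metric close to $g$. The suspension of $D_0$ is an invariant set of positive Liouville measure, and by Abramov's formula the flow has positive entropy on it. For the round metric every geodesic is elliptic, and nearby metrics have positive curvature.
\end{proof}

Irie's closing lemma \cite{Ir} reads as follows. \emph{If $\a$ is a contact form on a closed $3$-manifold and $k\ge0$ is not identically zero, then for some $s\in[0,1]$ the form $(1+sk)\a$ has a closed Reeb orbit that meets $\supp k$.}

\begin{proof}[Proof of Corollary \ref{closing}]
Let $O$ be the union of the orbits through $U\cup\iota U$. Then $K=\overline O\subset\C$. Choose an $\iota$-invariant $k\ge0$, not identically zero, with support in $U\cup\iota U$. Irie's lemma, applied to small multiples of $k$, gives arbitrarily small $s$ such that the reversible form $\a'=(1+sk)\a$ has a closed orbit meeting $\supp k$. After applying $\iota$ if necessary, it meets the compact set $\supp k$ at a point of $U$; we choose $k=k_1+k_1\circ\iota$ with $\supp k_1\subset U$, so that this point lies in $\supp k_1$.

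The closed set $SM\setminus O$ is invariant under $X$, and the Reeb field of $\a'$ equals $X$ on it. So the closed orbit stays in $O$. Theorem \ref{main} turns it into a closed geodesic of a conformal metric close to $g$. As $\Psi$ is close to the identity, this geodesic meets $U$.
\end{proof}

For the last corollary assume $\C=SM$. Then $M=S^2$, since otherwise the universal cover would contain a minimizing line. Let
$$\N=\{h\in C^\infty(M):h=Xu\text{ for some }u\in C^\infty(SM)\}.$$
We call functions on $SM$ even or odd with respect to $\iota$. The operator $X$ reverses parity, so $u$ can be taken odd. For the same reason, if $\l=0$ and $k$ is even in Theorem \ref{linear}, we can take $u$ odd and $f$ a function on $M$.

The next lemma is a global form of the cancellation of singularities in \cite{SU,MSU}. We use \cite[Theorem 26.1.5]{Ho}. \emph{Let $I$ be a compact interval on a bicharacteristic of $X$ that projects injectively to the cosphere bundle. For every $n$ there is $w\in C^n(SM)$ such that $\WF(w)$ is the cone over $I$ and $\WF(Xw)$ is the cone over the endpoints of $I$.}

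\begin{Lemma}\label{kernel}
The space $\N$ is infinite dimensional.
\end{Lemma}

\begin{proof}
Let $\z(t)$ be a bicharacteristic of $X$. As in Lemma \ref{parametrix}, $J(t)=\<\z(t),V\>$ is a nontrivial Jacobi field. By compactness there is a length such that every geodesic segment of that length contains conjugate points. So $J$ has infinitely many zeros in both directions.

Take consecutive zeros between which $J>0$, and let $I$ be a slightly larger interval. Then $J<0$ at the endpoints of $I$. The projection of $I$ to the cosphere bundle is injective. Indeed, a period of the projected curve would be a period of the sign of $J$, and so would be longer than $I$.

Let $w$ be given by the quoted theorem, with $n=d+4$. The underlying orbit in $SM$ is disjoint from its image under $\iota$, and $\iota$ preserves $V$. After replacing $w$ by its odd part, we may therefore assume that $w$ is odd, that $w$ is singular along $I$, and that $\<\z,V\><0$ on $\WF(Xw)$.

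In a trivialization, $\Pi_1$ is the Fourier multiplier by the indicator function of $\{m\ge1\}$. Hence $\Pi_1Xw$ is smooth. For the same reason $u=\Pi_1w$ is singular at the points of $I$ where $J>0$, and regular at the endpoints of $I$. By propagation of singularities, $Xu$ is not smooth. Since $w$ is odd, comparison of modes shows that
$$h=Xu-\Pi_1Xw$$
is a function on $M$. Taking real or imaginary parts, we obtain a real odd function $u\in C^{d+1}(SM)$ and a real function $h\in C^d(M)$, not smooth, such that $k=Xu-h$ is smooth.

Choose smooth odd $u_j\to u$ in $C^{d+1}$ and smooth $h_j\to h$ in $C^d(M)$. By Theorem \ref{linear} with $K=SM$, we can write
$$Xu_j-h_j=Xu_j'+f_j,\qquad k=Xu'+f,$$
with smooth functions $f_j,f$ on $M$ such that $f_j\to f$ uniformly. Then $h_j+f_j\in\N$, and these functions converge uniformly to the non-smooth function $h+f$. So $\N$ is not closed in $C^0(M)$, and it cannot be finite dimensional.
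\end{proof}

\begin{proof}[Proof of Corollary \ref{flexible}]
Let $h_0=Xu_0$ with $u_0$ odd. Define $Z$ by $\a(Z)=u_0$ and $i_Zd\a=-du_0$ on $\ker\a$. Then $Z$ is $\iota$-invariant and $\Lie_Z\a=h_0\a$. Its flow $\psi_s$ satisfies
$$\psi_s^*\a=\a+sh_0\a+e_s,$$
where $e_s$ is reversible and is $O(s^2)$ in every $C^r$ norm. Apply Proposition \ref{NM} with $K=SM$, $A=sh_0\a$ and $e=e_s$. It gives
$$(\psi_s\circ\Psi)^*\a=(1+h_s)\a,\qquad|h_s-sh_0|_l=O(|s|^{3/2}).$$
So $\psi_s\circ\Psi$ conjugates the two geodesic flows and preserves time.

Suppose that $(1+h_s)^2g=F_s^*g$ for diffeomorphisms $F_s$ and a sequence of nonzero $s\to0$. The $F_s$ belong to the conformal group of the sphere $(M,g)$, which is a Lie group of dimension $6$. They and their inverses are uniformly Lipschitz, so a subsequence converges to an isometry. After composing on the left with isometries, we may write $F_s=\exp Y_s$. Here $Y_s\to0$ in a fixed complement of the Killing fields within the conformal Killing fields. Then
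$$h_s=\tfrac12\dv Y_s+O(|Y_s|^2),$$
and $\dv$ is injective on that complement. So $|Y_s|=O(|s|)$. Dividing by $s$ and passing to the limit, we find that $h_0$ is the divergence of a conformal Killing field. Such functions form a space of dimension at most $6$. Together with Lemma \ref{kernel}, this proves the corollary.
\end{proof}

\end{document}
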